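\documentclass[11pt,english]{smfart}

\usepackage{a4wide,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremM}{Theorem M}
\newtheorem*{theoremBH}{Theorem BH}
\newtheorem*{theoremIS}{Theorem IS}
\newtheorem*{propositionIS}{Proposition IS}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ren}{\mathcal{R}}

\numberwithin{equation}{section}

\title{Quadratic Siegel disks that spiral about the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Siegel disk of $e^{2\pi i\theta}z+z^2$ when $\theta$ is a quadratic irrational.
McMullen proved that it is self-similar about the critical point, and that it does not spiral there if the continued fraction of $\theta$ has odd period.
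In 1999, Buff and Henriksen asked whether it can spiral at all, and whether, for some odd period, it can fail to contain a triangle with a vertex at the critical point.
We show that both things happen.
For $\theta=[a,1,a,1,\ldots]$ with $a$ large, the disk spirals and the argument of its scaling ratio is within $1/4$ of $\pi/4$.
We also prove that spiraling occurs for almost all long even periods of high type.
\end{abstract}

\maketitle

\section{Introduction}

A classical feature of Julia sets is their self-similarity about repelling periodic points.
The scaling ratio is the multiplier of the cycle, and spirals appear as soon as it is not real, which can be checked by a finite computation.
The boundary of a Siegel disk may be self-similar too.
Its scaling ratio, however, is only defined by a limiting process, and it is much harder to tell whether it is real.

Write $e(x):=e^{2\pi ix}$.
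Let $\theta=[a_1,a_2,\ldots]=1/(a_1+1/(a_2+\cdots))$ have bounded partial quotients, and let $\Delta$ be the Siegel disk at the origin of
$$
P_\theta(z):=e(\theta)z+z^2 .
$$
By work of Douady, Ghys, Herman and \'Swi\c{a}tek (see~\cite{Do}), $\partial\Delta$ is a Jordan curve through the critical point~$\omega$.
There is thus a homeomorphism $\phi$ from $\overline\Delta$ to the closed unit disk, conformal in $\Delta$, with $\phi\circ P_\theta=e(\theta)\phi$ and $\phi(\omega)=1$.
Set
$$
\Omega(z):=\arg(1-z/\omega),
$$
the branch being continuous on $\overline\Delta\setminus\{\omega\}$ and zero at the origin.
One says that $\partial\Delta$ \emph{spirals} if $\Omega$ is unbounded on $\partial\Delta\setminus\{\omega\}$.
It is equivalent to ask that $\Omega$ be unbounded on $\Delta$, since from any point of $\Delta$ one reaches $\partial\Delta$ by moving radially away from~$\omega$.

\medskip

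Suppose that $\theta$ is a quadratic irrational, so that $(a_n)$ is eventually periodic, with least period~$s$.
Let $\mu$ be the product of the numbers $[a_n,a_{n+1},\ldots]$ over one period.
McMullen~\cite[Theorem~7.1 and Corollary~7.5]{Mc} obtained the following result.

\begin{theoremM}
If $s$ is even, there is a complex number $\lambda$, with $0<|\lambda|<1$, such that
$$
\phi^{-1}\big(\phi(z)^\mu\big)-\omega\sim\lambda(z-\omega)\qquad\text{as $z\to\omega$ in $\overline\Delta$}.
$$
If $s$ is odd, there is an analogous self-similarity which reverses orientation, and $\partial\Delta$ does not spiral.
\end{theoremM}

The number $\lambda$ is called the \emph{scaling ratio}.
Buff and Henriksen~\cite{BH} went further for some odd periods, including that of the golden mean.

\begin{theoremBH}
If $\theta=[a,a,a,\ldots]$ with $a\le 23$, then $\Delta$ contains a triangle with a vertex at~$\omega$.
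\end{theoremBH}

They asked whether $\partial\Delta$ spirals for some quadratic irrational \cite[Question~1]{BH}, and reported experiments suggesting that it does for $[2,1,2,1,\ldots]$.
Since then, Gaidashev~\cite{Ga} has given new bounds for $|\lambda|$, and Dudko, Lim and Lyubich~\cite{DLL} have shown that the rescaled limits of the dynamics are determined by their combinatorics, for all rotation numbers.
To our knowledge, no example of spiraling has been established.
Our first result provides an infinite family of them.

\begin{theorem}\label{th1}
There is an integer $N$ with the following property.
If $a\ge N$ and $\theta=[a,1,a,1,\ldots]$, then $\Omega(z)\to+\infty$ as $z\to\omega$ in $\overline\Delta$, and
$$
\Big|\arg\lambda-\frac\pi4\Big|\le\frac14 .
$$
In particular, $\partial\Delta$ spirals and $\lambda$ is not real.
\end{theorem}

The same integer $N$ serves throughout the paper.
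Among long even periods made of large partial quotients and isolated ones, spiraling turns out to be the rule.

\begin{theorem}\label{th2}
Let $c_0,\ldots,c_{p-1}$ be integers in an interval $[N,B]$.
Consider the $2^{p-1}$ words of even length obtained from $c_0\cdots c_{p-1}$ by inserting a $1$ after some of the letters, and the purely periodic continued fractions $\theta$ that they generate.
Then $\partial\Delta$ spirals for all but at most $C\,2^p/\sqrt p$ of these words, where $C$ depends only on~$B$.
\end{theorem}

Buff and Henriksen also asked whether there is a quadratic irrational of odd period for which $\Delta$ contains no triangle with a vertex at $\omega$ \cite[Question~3]{BH}, and they noted that this is related to their first question.
In the terminology of~\cite{AFSS}, a point of a compact set $X\subset\mathbb C$ is a \emph{spiral point} if every segment issued from it meets both the interior and the complement of~$X$.
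This can happen at $\omega$ even though $\Omega$ is bounded.

\begin{theorem}\label{th3}
Let $a\ge N$, and let $\theta$ be the purely periodic continued fraction whose period $a,1,a,1,\ldots,a,1,a$ has odd length $2k+1$.
If $k$ is large enough, then $\omega$ is a spiral point of~$\overline\Delta$.
In particular, $\Delta$ contains no triangle with a vertex at~$\omega$.
\end{theorem}

The proofs use the near-parabolic renormalization of Inou and Shishikura~\cite{IS}.
Each large partial quotient corresponds to a change of coordinates fixing the critical value.
We show that this change of coordinates turns by roughly a right angle, in a direction given by the parity of the index of the partial quotient.
The reason is that orbits leave the critical value horizontally in the Fatou coordinate, whereas the center of the next Siegel disk lies vertically above it.
These angles add up, and they are halved at the critical point.
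The integer $N$ comes from a compactness argument and is not explicit, so the particular number $[2,1,2,1,\ldots]$ is not covered.

\section{Near-parabolic renormalization}

This section collects what we need from the theory of Inou and Shishikura.
Let $E$ be the filled ellipse $\big(\frac{x+0.18}{1.24}\big)^2+\big(\frac{y}{1.04}\big)^2\le1$, and set
$$
\Pi(z):=z(1+z)^2,\qquad K(\zeta):=-\frac{4\zeta}{(1+\zeta)^2},\qquad U:=K(\widehat{\mathbb C}\setminus E),\qquad v:=-\frac4{27}.
$$
The class $\mathcal{IS}$ consists of the maps $\Pi\circ\psi^{-1}$, defined on $\psi(U)$, where $\psi:U\to\mathbb C$ is univalent, $\psi(0)=0$ and $\psi'(0)=1$.
Put $Q(z):=z+\frac{27}{16}z^2$ and, for real $\alpha$,
$$
\F_\alpha:=\big\{z\mapsto h(e(\alpha)z)\ \big|\ h\in\mathcal{IS}\cup\{Q\}\big\}.
$$
All these maps have critical value $v$, and $\F_0$ is compact.
Each $h\in\F_0$ has an attracting Fatou coordinate $\Phi_h$.
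It maps an attracting petal conformally onto the right half-plane, conjugates $h$ to the translation by $1$, and satisfies $\Phi_h(v)=1$.

The next statement comes from \cite{IS} and \cite[Propositions~12 and~13]{BC}.
We follow the account in \cite[\S\S2.1--2.2]{SY}, except that no complex conjugation is built into the renormalization.

\begin{theoremIS}
There are $\alpha_*>0$ and an integer $k_*$ such that the following holds for $0<\alpha\le\alpha_*$ and $f=h(e(\alpha)\,\cdot)\in\F_\alpha$.
\begin{itemize}
\itemsep3pt
\item[(a)] The map $f$ has a fixed point $\sigma_f\ne0$, which tends to $0$ with $\alpha$.
There is a conformal map $\Phi_f$ from a Jordan domain with $0$ and $\sigma_f$ on its boundary onto the strip $0<\re\zeta<\lfloor1/\alpha\rfloor-k_*$.
It conjugates $f$ to the translation by $1$, $\Phi_f(v)=1$, and $\Phi_f^{-1}(\zeta)\to0$ as $\im\zeta\to+\infty$.
\item[(b)] If $f$ tends to $h_0\in\F_0$, then $\Phi_f^{-1}\to\Phi_{h_0}^{-1}$ locally uniformly on the right half-plane.
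\item[(c)] There is a map $\Ren_\alpha h\in\mathcal{IS}$ such that $\Ren f:=(\Ren_\alpha h)(e(-1/\alpha)\,\cdot)$ is a return map to
$$
\mathcal C_f:=\Phi_f^{-1}\big(\{1/2\le\re\zeta\le3/2,\ \im\zeta>-2\}\big).
$$
That is, if $z\in\mathcal C_f$ and $w=v\,e(\Phi_f(z))$ is in the domain of $\Ren f$, then some iterate $z'=f^\ell(z)$, $\ell\ge1$, is defined, lies in $\mathcal C_f$, and satisfies $v\,e(\Phi_f(z'))=\Ren f(w)$.
The map $\psi$ associated with $\Ren_\alpha h$ extends univalently to a fixed neighborhood of~$\overline U$.
\end{itemize}
\end{theoremIS}

The elements of $\mathcal{IS}$ for which $\psi$ has a quasiconformal extension to $\mathbb C$ form a Teichm\"uller space, with distance~$d_T$.
By the last assertion of~(c), all the maps $\Ren_\alpha h$ lie in a compact subset of this space.
The following complement, for which we refer to \cite[\S2 and Main Theorems~2 and~3]{IS} and \cite{CS}, is needed only for Theorem~\ref{th2}.

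\begin{propositionIS}
The maps $\Ren_\alpha$ contract $d_T$ by a uniform factor $\kappa<1$.
Both $\Phi_f$ and $\Ren_\alpha h$ extend to complex values of $\alpha$ near $(0,\alpha_*]$, and they depend holomorphically on $(\alpha,h)$.
\end{propositionIS}

Negative values of $\alpha$ are handled by symmetry.
The involution $f^*(z):=\overline{f(\bar z)}$ exchanges $\F_\alpha$ and $\F_{-\alpha}$, and for $\alpha<0$ we set $\Ren f:=(\Ren f^*)^*$.
Thus $\Ren$ maps $\F_\alpha$ into $\F_{-1/\alpha}$ for both signs.

\section{Some estimates on Fatou coordinates}

We work in the variable $Z=-4/z$, in which the critical value is~$27$.
For $f\in\F_\alpha$ with $0\le\alpha\le\alpha_*$, set
$$
F(Z):=-\frac4{f(-4/Z)},\qquad Z_f(t):=-\frac{4}{\Phi_f^{-1}(1+t)}.
$$
The function $Z_f$ is univalent, $Z_f(0)=27$ and $Z_f(t+1)=F(Z_f(t))$.
We need to control it on
$$
\Sigma:=\{t\in\mathbb C\mid \operatorname{dist}(t,i[0,\infty))\le2/5\}.
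$$

\begin{proposition}\label{prop:Z}
After decreasing $\alpha_*$, there is $c>0$ such that, for $0<\alpha\le\alpha_*$ and $f\in\F_\alpha$,
\begin{itemize}
\itemsep3pt
\item[(i)] $\re(e^{-i\pi/6}Z_f(t))>27/4$ on $\Sigma$;
\item[(ii)] $|Z_f'(0)|<19$ and $|\arg Z_f'(0)|<1/2$;
\item[(iii)] $\im Z_f(iy)>0$ for $y>0$;
\item[(iv)] $|Z_f(t)|\ge c\im t$ on $\Sigma$, and $Z_f'(t)/Z_f(t)\to-2\pi i\alpha$ as $\im t\to+\infty$ in the domain of~$Z_f$.
\end{itemize}
\end{proposition}

Estimates of this kind occur in \cite[\S5]{IS}, in \cite{Ch}, and in \cite{SY}, where an invariant half-strip is also constructed.
We give a full proof because the constants matter here.
We begin with the parabolic case, using Goluzin's inequality as Inou and Shishikura do.

\begin{lemma}\label{lem:par}
Every $h\in\F_0$ satisfies {\rm(i)} and {\rm(ii)}, and $\re Z_h'(iy)>0$ for $y\ge0$.
\end{lemma}

\begin{proof}
Set $D(Z):=F(Z)-Z$ and $V:=\{\im Z\ge0,\ \re(e^{-i\pi/6}Z)\ge23\}$.
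We first check that $|\arg D(27)|\le0.32$ and that, on $V$,
\begin{equation}\label{eq:D}
-0.63\le\arg D\le0.35,\qquad 0<|D|\le15.86,\qquad|F'-1|\le0.18.
\end{equation}
For $h=Q$ this follows at once from $D(Z)=\frac{27}4Z/(Z-\frac{27}4)$.

Let $h=\Pi\circ\psi^{-1}$ and $r:=1.42$.
As $E$ lies in the disk $|\zeta|\le r$, the function
$$
u(\zeta):=-\frac4{\psi(K(\zeta))}=\zeta+\gamma_0+\sum_{n\ge1}\gamma_n\zeta^{-n}
$$
is univalent and omits $0$ for $|\zeta|>r$.
Hence $|\gamma_0|\le2r$ and, by the area theorem, $|\gamma_n|\le r^{n+1}$.
A computation gives $F(u(\zeta))=\zeta+10+R(\zeta)$, where
$$
R(\zeta):=\frac1\zeta+\frac{48\zeta}{(\zeta-1)^2}+\frac{64\zeta^2}{(\zeta-1)^4}=\frac{49}\zeta+\cdots
$$
has positive coefficients as a series in $1/\zeta$.
Evaluating the majorant series at $20$, we find for $|\zeta|\ge20$ that
$$
|u(\zeta)-\zeta|\le2.95,\quad|u'(\zeta)-1|\le0.006,\quad|R(\zeta)-49/\zeta|\le0.46,\quad|R'(\zeta)|\le0.172 .
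$$
Every $Z\in V$ is therefore of the form $u(\zeta)$ with $|\zeta|>20$ and $|\zeta-Z|<3$.
We get $|F'(Z)-1|\le0.178/0.994<0.18$ and
$$
D(Z)=(10+\xi)+49/\zeta,\qquad|\xi|\le3.41 .
$$
In particular $|D-10|\le5.86$, which gives the bounds on $|D|$ and the lower bound on $\arg D$.
Since $-0.16<\arg\zeta<2\pi/3$, both $10+\xi$ and $49/\zeta$ lie in the convex cone of arguments $[-2\pi/3,0.35]$, and \eqref{eq:D} follows.
For $Z=27$ we have $|49/\zeta-49/27|\le0.23$, so $|\arg D(27)|\le\arcsin(3.64/11.8)<0.32$.

\medskip

Recall that a univalent function $g(z)=z+\cdots$ on the unit disk satisfies
$$
\Big|\log\frac{z^2g'(z)}{g(z)^2}\Big|\le\log\frac1{1-|z|^2},\qquad
\Big|\arg\frac{g(z)}z\Big|\le\log\frac{1+|z|}{1-|z|}
$$
(see~\cite{Du}).
Let $t=iy$.
Since $Z_h$ is univalent for $\re t>-1$, we may take
$$
g(z)=\frac{Z_h\big(t+\frac{2z}{1-z}\big)-Z_h(t)}{2Z_h'(t)}
$$
and $z=1/3$.
With $Z=Z_h(t)$, this yields
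$$
\Big|\log\frac{Z_h'(t)^2F'(Z)}{D(Z)^2}\Big|\le\log\frac98,\qquad\Big|\arg\frac{Z_h'(t)}{D(Z)}\Big|\le\log2 .
$$
Suppose that $Z\in V$.
By the first inequality, $Z_h'(t)/D(Z)$ has modulus at most $1.172$ and argument within $0.15$ of a multiple of~$\pi$.
By the second, this multiple is~$0$.
Consequently
\begin{equation}\label{eq:Zprime}
-0.78\le\arg Z_h'(t)\le0.5<\pi/6,\qquad|Z_h'(t)|\le18.6,
\end{equation}
and $|\arg Z_h'(0)|\le0.47$.
This proves~(ii).

By \eqref{eq:Zprime}, both $\im Z_h(iy)$ and $\re(e^{-i\pi/6}Z_h(iy))$ have a positive derivative in $y$ whenever $Z_h(iy)\in V$.
As $Z_h(0)\in V$, the curve never leaves $V$, and \eqref{eq:Zprime} holds for all $y\ge0$.

Finally, if $|t-iy|\le2/5$, the pseudo-hyperbolic distance from $t$ to $iy$ in the half-plane $\re t>-1$ is at most~$1/4$.
The growth theorem gives $|Z_h(t)-Z_h(iy)|\le\frac89|Z_h'(iy)|$, so that
$$
\re(e^{-i\pi/6}Z_h(t))\ge27\cos(\pi/6)-\tfrac89\cdot18.6>27/4 .\qedhere
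$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
By compactness, it is enough to treat the maps $f$ close to a fixed $h\in\F_0$.
Constants may depend on $h$, but not on~$f$.
On a given compact part of $\Sigma$, assertions (i)--(iii) follow from Lemma~\ref{lem:par} and Theorem~IS(b).
It remains to study large values of $y:=\im t$.

The computation above shows that $F(Z)=e(-\alpha)Z+A_f+O(1/Z)$ at infinity, where $A_f$ is $10-\gamma_0$ or $27/4$.
Thus $A:=A_h$ satisfies $|\arg A|<0.29$.
Put $Z_*:=-4/\sigma_f$.
From $F(Z_*)=Z_*$ we get $2\pi i\alpha Z_*\to A$ as $f\to h$.
Since $Z_f$ omits $Z_*$, we can write
\begin{equation}\label{eq:W}
Z_f(t)=Z_*\big(1-e(-\alpha W(t))\big),
\end{equation}
where $W$ is univalent and tends to $Z_h/A$ locally uniformly as $f\to h$.

Under the substitution $Z=Z_*(1-e(-\alpha w))$, the map $w\mapsto w+1$ becomes $Z\mapsto Z_*+e(-\alpha)(Z-Z_*)$, which differs from $F$ by $O(\alpha+1/|Z|)$.
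For $\im w>0$, the quantities $|Z|/\im w$ and $e^{-2\pi\alpha\im w}|dZ/dw|$ are bounded below.
Hence $F$ lifts, on a fixed upper half-plane, to a univalent map
$$
G(w)=w+1+\eta(w),\qquad\eta(w)=O\big(e^{-\pi\alpha\im w}/\im w\big).
$$

Fix a large $x_1$, and then a much larger $y_1$.
Since $Z_h(t)\sim At$ as $t\to\infty$ with $\re t\ge0$, for $f$ close to $h$ the relations
\begin{equation}\label{eq:start}
|W(t)-t|\le y/10,\qquad W(t+1)=G(W(t))
\end{equation}
hold near $t=x_1+iy_1$.
If they hold at $t=x_1+iy$ with $y\ge y_1$, the distortion theorem on the disk of radius $x_1$ about $t$ gives $|W'-1|\le1/20$ on the disk of radius~$2$.
So they persist for all $y\ge y_1$.

Applying $G$ or $G^{-1}$ at most $2y$ times changes $W(t)-t$ by $O(1)$.
In this way $W$ extends holomorphically to the region $y>\max(y_1,|\re t|)$, where it satisfies $|W(t)-t|\le y/2$ and the second relation in~\eqref{eq:start}.
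On a smaller region of the same kind, Cauchy's estimate gives $W''=O(1/y)$, and the functional equation then gives $W'=1+O(1/y)$.
A second application of Cauchy's estimate gives $W''=O(1/y^2)$, whence
$$
W'(t)=1+O\big(e^{-\alpha y}/y+1/y^2\big)
$$
for $y$ large and $|\re t|\le y/10$.
By integration, $W(t)-t=O(\log\min(y,1/\alpha))$ for $t\in\Sigma$ and $y$ large.

Assertion (iv) now follows from~\eqref{eq:W}.
Moreover $Z_f=-Z_*(e^q-1)$ with $q=-2\pi i\alpha W$, and
$$
|\arg(e^q-1)|\le\frac{|\im q|}{1-e^{-\re q}}\le2\pi\alpha|\re W|+\frac{|\re W|}{\im W}.
$$
There is therefore $y_2$ such that, for $f$ close to $h$, we have $|\arg Z_f(t)-\pi/2-\arg A|\le0.1$ whenever $t\in\Sigma$ and $y\ge y_2$.
As $0.39<\pi/6$ and $|Z_f(t)|\ge cy$, this gives (i) and (iii) for $y\ge y_2$, after increasing $y_2$ if necessary.
\end{proof}

We now pass to logarithmic coordinates.
For $0<\alpha\le\alpha_*$ and $f\in\F_\alpha$, set
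$$
\chi_f(t):=\frac i{2\pi}\log\frac{Z_f(t)}{27},\qquad\chi_f(0)=0,
$$
so that $v\,e(\chi_f(t))=\Phi_f^{-1}(1+t)$.
For $-\alpha_*\le\alpha<0$, set $\chi_f(t):=-\overline{\chi_{f^*}(-\bar t)}$.

\begin{corollary}\label{cor:twist}
Let $0<|\alpha|\le\alpha_*$ and $f\in\F_\alpha$.
Then $\chi_f$ maps $\Sigma$ univalently into its interior, $|\chi_f'(0)|<1/8$, and $\chi_f(t)\to\infty$ as $t\to\infty$ in $\Sigma$, uniformly in~$f$.
Choose the branch of $\arg(\chi_f(t)/t)$ on $\Sigma$ that tends to $0$ at infinity, and let $\tau(f)$ be its value at $t=0$.
Then
$$
\Big|\tau(f)-\frac\pi2\operatorname{sign}\alpha\Big|<\frac12 .
$$
\end{corollary}

\begin{proof}
By symmetry we may assume that $\alpha>0$.
By (i), $|\re\chi_f|<1/3$ and $\im\chi_f>-(\log4)/2\pi$ on~$\Sigma$.
Since $1/9+((\log4)/2\pi)^2<4/25$, the image lies in the interior of~$\Sigma$.
The next two claims follow from (ii) and~(iv).

By (iii), the curve $\chi_f(iy)$, $y>0$, stays in the left half-plane.
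Its argument, taken in $(\pi/2,3\pi/2)$, tends to $\pi/2$ as $y\to\infty$ and to $\pi+\arg Z_f'(0)$ as $y\to0$.
Hence $\tau(f)=\pi/2+\arg Z_f'(0)$, and (ii) applies.
\end{proof}

\section{Winding about the critical point}

From now on, $N\ge2$ is a fixed integer larger than $1/\alpha_*$, and $B\ge N$.

\begin{definition}
The number $\theta=[a_1,a_2,\ldots]$ is of \emph{type $(N,B)$} if each $a_i$ either equals $1$ or lies in $[N,B]$, if $a_1\ne1$, and if no two consecutive $a_i$ equal~$1$.
We then let $1=i_0<i_1<\cdots$ be the indices with $a_i\ne1$, and set $\varepsilon_n:=(-1)^{i_n-1}$.
\end{definition}

Fix such a number, and put
$$
\alpha_n:=\varepsilon_n\,[a_{i_n}+\delta_n,\ a_{i_n+1},\ a_{i_n+2},\ldots],
$$
where $\delta_n=1$ if $a_{i_n}$ is preceded by a $1$, and $\delta_n=0$ otherwise.
Then $\alpha_0=\theta$ and $|\alpha_n|<1/N$.
The identity $1-[1,a,\ldots]=[a+1,\ldots]$ shows that $\alpha_{n+1}\equiv-1/\alpha_n\pmod1$.
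We can thus define $f_n\in\F_{\alpha_n}$ by $f_0:=Q(e(\theta)\,\cdot)$ and $f_{n+1}:=\Ren f_n$.
As $f_0$ is linearly conjugate to $P_\theta$, we let $\Delta$, $\omega$, $\phi$ and $\Omega$ refer to~$f_0$.
Finally, set
$$
\chi_n:=\chi_{f_n},\qquad\tau_n:=\tau(f_n),\qquad X_n:=\chi_0\circ\cdots\circ\chi_{n-1},\qquad\beta_n:=|\alpha_0\cdots\alpha_{n-1}| .
$$
By Corollary~\ref{cor:twist}, $X_n$ maps $\Sigma$ univalently into itself, and
\begin{equation}\label{eq:tau}
|\tau_n-\varepsilon_n\pi/2|<1/2 .
\end{equation}
All three theorems rest on the following formula.

\begin{proposition}\label{prop:wind}
There are a constant $C$, depending only on $B$, and points $z_n\in\Delta$ tending to $\omega$, such that
$$
\Big|\Omega(z_n)-\frac12\sum_{k<n}\tau_k\Big|\le C .
$$
Moreover, $\phi(z_n)=e(w_n)$ with $C^{-1}\beta_n\le|w_n|\le C\beta_n$.
\end{proposition}

The maps $f_n$ are univalent on a common disk about $0$, and the partial quotients of $|\alpha_n|$ are at most $B+1$.
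By the uniform version of Siegel's theorem (see~\cite{Yo}), their linearization domains contain a common disk $\{0\}\cup\{v\,e(t)\mid\im t>Y\}$, where $Y>0$ depends only on~$B$.
Write the linearizing coordinate of $f_n$ at $v\,e(t)$ as $e(\Lambda_n(t))$, normalized by $\Lambda_n(t)-t\to0$ as $\im t\to+\infty$.
The maps $\Lambda_n$ are univalent.
By the distortion theorem, $\Lambda_n(t)-t$ and $\log|\Lambda_n'(t)|$ are uniformly bounded for $\im t\ge Y+1$.
Let $\Sigma_Y$ be the set of interior points of $\Sigma$ with $\im t>Y$.

Two lemmas relate these objects to~$\Delta$.
The second is the usual compatibility between renormalization and linearization, as in~\cite{Do,Yo}.

\begin{lemma}\label{lem:in}
If $t\in\Sigma_Y$, then $v\,e(X_n(t))\in\Delta$.
\end{lemma}

\begin{proof}
Call a point \emph{persistent} for $f_k$ if its orbit is defined for all time and does not tend to infinity.
Let $t\in\Sigma$, and suppose that $v\,e(t)$ is persistent for $f_{k+1}$.
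By Theorem~IS(c), the $f_k$-orbit of $v\,e(\chi_k(t))$ returns infinitely often to the bounded set $\mathcal C_{f_k}$, or to the mirror image of $\mathcal C_{f_k^*}$ if $\alpha_k<0$.
This point is thus persistent for~$f_k$.

By descending induction, the open connected set $v\,e(X_n(\Sigma_Y))$ lies in the filled Julia set of~$f_0$.
It accumulates at $0$, so it is contained in~$\Delta$.
\end{proof}

\begin{lemma}\label{lem:lin}
The function $\Lambda_n\circ\chi_n-|\alpha_n|\Lambda_{n+1}$ is constant for $\im t$ large.
\end{lemma}

\begin{proof}
By symmetry, assume that $\alpha_n>0$, and set $M:=\alpha_n^{-1}\Lambda_n\circ\chi_n$.
The functional equations give $M(t+1)-M(t)\in1+\alpha_n^{-1}\mathbb Z$, while $M'(t)\to1$ as $\im t\to+\infty$ by Proposition~\ref{prop:Z}(iv).
Hence $M(t+1)=M(t)+1$, and $e(M(t))$, as a function of $v\,e(t)$, is a conformal coordinate near~$0$.

Let $|\re t|\le1/2$ with $\im t$ large.
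By Theorem~IS(c), $f_{n+1}(v\,e(t))=v\,e(t')$, where $v\,e(\chi_n(t'))$ belongs to the $f_n$-orbit of $v\,e(\chi_n(t))$.
Thus $\im M(t')=\im M(t)$.
In our coordinate, $f_{n+1}$ preserves the modulus, so it is a rotation.
Since $\alpha_{n+1}$ is irrational, the linearizing coordinate is unique up to a factor, and $M-\Lambda_{n+1}$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wind}]
Let $t_0:=i(Y+1)$.
Since $f_0$ is a bijection of $\Delta$, Lemma~\ref{lem:in} provides a point $z_n\in\Delta$ with $f_0(z_n)=v\,e(X_n(t_0))$.
We have $|X_n'(0)|\le8^{-n}$, so $X_n(t_0)\to0$ by the distortion theorem, and $z_n\to\omega$.

The ratio $X_n(t)/t$ is the product, for $k<n$, of the ratios $\chi_k(t')/t'$ taken at $t'=\chi_{k+1}\circ\cdots\circ\chi_{n-1}(t)$.
The branch of $\arg(X_n(t)/t)$ that tends to $0$ at infinity therefore takes the value $\sum_{k<n}\tau_k$ at $t=0$.
Since the maps $X_n/X_n'(0)$ are normalized and univalent on $\Sigma$, we get
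\begin{equation}\label{eq:sum}
\arg\frac{X_n(t_0)}{t_0}=\sum_{k<n}\tau_k+O(1).
\end{equation}
Now $1-f_0(z)/v=(1-z/\omega)^2$, and the curve $v\,e(X_n(iy))$, $Y+1\le y\le\infty$, joins $f_0(z_n)$ to $0$ inside~$\Delta$.
Hence $2\Omega(z_n)$ is the value at $t_0$ of the branch of $\arg(1-e(X_n(t)))$ that tends to $0$ at infinity.
The function $(1-e(t))/t$ has no zero and a bounded argument on $\Sigma$.
So $2\Omega(z_n)$ differs from the left-hand side of \eqref{eq:sum} by a bounded amount, which proves the first assertion.

\medskip

Define a conformal map $\Lambda$ from $\{t\mid v\,e(t)\in\Delta\}$ onto the upper half-plane by $e(\Lambda(t))=\phi(v\,e(t))/\phi(v)$, and set $w_n:=\Lambda(X_n(t_0))$.
Then $\phi(z_n)=e(w_n)$, and $\Lambda-\Lambda_0$ is constant.
By the two lemmas and analytic continuation,
\begin{equation}\label{eq:lin}
\Lambda\circ X_n-\beta_n\Lambda_n\quad\text{is constant on }\Sigma_Y .
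\end{equation}
The one-quarter theorem at $t_0$ gives $\im w_n\ge C^{-1}\beta_n$.

For the upper bound, Corollary~\ref{cor:twist} lets us choose $t_1=iY_1$, with $Y_1\ge Y+1$, such that $\im\chi_n(t_1)\ge Y+1$ for all~$n$.
The points $\chi_n(t_1)$ are bounded, by the distortion theorem.
Apply \eqref{eq:lin} at level $n+1$ to $t_0$ and $t_1$, and at level $n$ to $\chi_n(t_1)$ and~$t_0$.
This gives $w_{n+1}-w_n=O(\beta_n)$.
Thus $w_n$ converges, and its limit is an integer because $\phi(z_n)\to1$.
Subtracting this integer from $\Lambda$, we obtain $w_n=O(\beta_n)$.
\end{proof}

\section{Proof of Theorems~\ref{th1}, \ref{th2} and~\ref{th3}}

It only remains to examine the signs $\varepsilon_n$ in each case.

\begin{proof}[Proof of Theorem~\ref{th1}]
Here $\varepsilon_n=1$ for all $n$, and $\alpha_n=\theta/(1+\theta)=\mu$ for $n\ge1$.
The function $g(w):=\Omega(\phi^{-1}(e(w)))$ is continuous on $\{\im w\ge0,\ 0<|w|<1\}$.
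By Theorem~M and connectedness, $g(\mu w)-g(w)$ tends to some determination $\nu$ of $\arg\lambda$ as $w\to0$.
Therefore
\begin{equation}\label{eq:g}
g(w)=(\nu+o(1))\frac{\log|w|}{\log\mu}\qquad(w\to0).
\end{equation}
Taking $w=w_n$ and using Proposition~\ref{prop:wind}, we find
$$
\nu=\lim_{n\to\infty}\frac1{2n}\sum_{k<n}\tau_k .
$$
By \eqref{eq:tau}, $|\nu-\pi/4|\le1/4$.
In particular $\nu>0$, and \eqref{eq:g} shows that $\Omega(z)\to+\infty$ as $z\to\omega$.
\end{proof}

For Theorem~\ref{th2}, the errors in \eqref{eq:tau} may well exceed the sum of the main terms.
We get around this by showing that a change of signs has little effect far from where it occurs.

\begin{lemma}\label{lem:local}
There are $C_1>0$ and $\rho<1$, depending only on $B$, with the following property.
Let $\theta$ and $\theta'$ be of type $(N,B)$, with the same sequence of partial quotients different from~$1$.
If $n\ge d\ge1$ and $\varepsilon_k=\varepsilon_k'$ for $|k-n|<d$, then $|\tau_n-\tau_n'|\le C_1\rho^d$.
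\end{lemma}

\begin{proof}
By \eqref{eq:tau}, we may assume that $d\ge2$.
Write $f_k=h_k(e(\alpha_k)\,\cdot)$.
For $k\ge1$, the pairs $(\alpha_k,h_k)$ lie in a compact set on which $\alpha\ne0$, and which depends only on~$B$.
By Proposition~IS, both $\Ren_\alpha h$ and $\tau$ are Lipschitz functions of $(\alpha,h)$ on this set.

For $n-d+2\le k\le n$, the numbers $\alpha_k$ and $\alpha_k'$ have the same sign and the same first $d-1$ partial quotients.
Hence $\alpha_k-\alpha_k'=O(2^{-d})$ and
$$
d_T(h_{k+1},h_{k+1}')\le\kappa\,d_T(h_k,h_k')+O(2^{-d}).
$$
It follows that $d_T(h_n,h_n')=O(\kappa^d+2^{-d})$, and the same bound holds for $\tau_n-\tau_n'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We use Sperner's theorem, as Erd\H{o}s~\cite{Er} did for the Littlewood--Offord problem.
Since the words have even length, the sequence $(\varepsilon_n)$ has period~$p$.
The words correspond bijectively to the vectors $(\varepsilon_1,\ldots,\varepsilon_{p-1})\in\{\pm1\}^{p-1}$.
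Call such a vector \emph{bad} if $\partial\Delta$ does not spiral.
For a bad vector, the sums $\sum_{k<n}\tau_k$ are bounded, by Proposition~\ref{prop:wind}.

Fix an integer $L$ with $L(\pi-1)\ge1+2C_1/(1-\rho)$.
We may assume that $p$ is large.
Choose $m:=\lfloor(p-1)/L\rfloor$ disjoint intervals of $L$ integers in $\{1,\ldots,p-1\}$, which we call \emph{blocks}.
Suppose that $\varepsilon$ equals $-1$ on $j\ge1$ blocks, and that $\varepsilon'$ is obtained by changing all the signs in these $j$ blocks to~$+1$.
We compare the sums of $\tau_n$ and of $\tau_n'$ over $p$ consecutive indices $n>p$.

At the $jL$ indices where the signs differ, $\tau_n'-\tau_n\ge\pi-1$ by~\eqref{eq:tau}.
For each $d\ge1$, at most $2j$ of the other indices lie at distance exactly $d$ from the set where the signs differ.
By Lemma~\ref{lem:local}, the sum of $\tau_n'-\tau_n$ is therefore at least
$$
jL(\pi-1)-2jC_1\sum_{d\ge1}\rho^d\ge1 .
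$$
As this holds for every such range of indices, $\varepsilon$ and $\varepsilon'$ cannot both be bad.

Now choose $\varepsilon$ uniformly at random.
Condition on the set of blocks on which it is constant, and on its values outside these blocks.
If there are $J\ge1$ such blocks, their signs are uniformly distributed in $\{\pm1\}^J$, and we have just seen that the bad choices form an antichain.
By Sperner's theorem, their proportion is at most $2^{-J}\binom J{\lfloor J/2\rfloor}\le J^{-1/2}$.
The variable $J$ is binomial with parameters $m$ and $2^{1-L}$, so $J\ge2^{-L}m$ outside an event of probability $O(1/m)$.
The proportion of bad vectors is thus $O(p^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
The number $\theta$ is of type $(N,a)$, and $(\varepsilon_n)$ consists of alternating runs of $k+1$ equal signs.
The constant $C$ of Proposition~\ref{prop:wind} does not depend on~$k$.
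If $k$ is large, then for every multiple $n$ of $2k+2$,
$$
\Omega(z_{n+k+1})-\Omega(z_n)\ge(k+1)\frac{\pi-1}4-2C>2\pi .
$$
Since $\Delta$ is a Jordan domain and $z_n\to\omega$, we can join $z_n$ to $z_{n+k+1}$ by paths $\Gamma_n\subset\Delta$ that shrink to $\omega$ as $n\to\infty$.
Each $\Gamma_n$ meets every half-line issued from $\omega$, and so does its reflection $2\omega-\Gamma_n$.

The map $f_0$ is injective on $\Delta$ and invariant under $z\mapsto2\omega-z$.
The open set $2\omega-\Delta$ is therefore disjoint from $\Delta$, hence from~$\overline\Delta$.
Every segment issued from $\omega$ thus meets both $\Delta$ and the complement of~$\overline\Delta$.
\end{proof}

\end{document}
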